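# The Lifshitz law for the three-dimensional stochastic Ising model at low temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Glauber dynamics for the Ising model on a cube of side $L$ in $\mathbb Z^3$ with plus boundary conditions, at a large but fixed inverse temperature. Lifshitz's law predicts that equilibrium is reached in time of order $L^2$. We prove that the mixing time is $L^{2+o(1)}$. This exponent was known only at or near zero temperature, and at fixed temperature no polynomial bound had been published. The main step shows that a slightly tilted interface moves at a speed almost linear in the applied force. It rests on a proof that the steps of such an interface do not bunch, and on a local flow that realizes lattice translations continuously.

## 1. Introduction

Let $\Lambda\subset\mathbb Z^3$ be a cube of side $L$ centered at the origin. The Ising measure with plus boundary conditions is
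$$\pi(\sigma)\propto\exp\bigl(-\beta\,\#\{x\sim y:\sigma_x\ne\sigma_y\}\bigr),\qquad \sigma\equiv+\text{ outside }\Lambda .$$
In the Glauber dynamics each spin is resampled from its conditional law at rate one. We write $P_t$ for the semigroup and $T_{\rm MIX}$ for the total variation mixing time.

At low temperature a droplet of minuses is expected to shrink by mean curvature, which suggests $T_{\rm MIX}\approx L^2$ [Li, FH]. In two dimensions the upper bound was improved in [Ma, MT, LMST], and Ganguly and Gheissari [GG] recently made it polynomial. In three dimensions the exponent $2$ was established at zero temperature in [CMST], and [La] extended this to higher dimensions. At fixed $\beta<\infty$ the best published bound we know is $\exp(O(L\log^2L))$ [Su]. Bodineau and Martinelli [BM] showed that the logarithmic Sobolev constant is at least of order $L^2$, up to logarithms.

Caputo, Lubetzky, Martinelli, Sly and Toninelli [CLMST] analyzed the Solid-On-Solid approximation of the three-dimensional interface, and listed the Ising problem among their open questions. Our main result determines the exponent.

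**Theorem 1.** *There is $\beta_0$ such that, for every fixed $\beta\ge\beta_0$,*
$$T_{\rm MIX}=L^{2+o(1)}\qquad\text{as }L\to\infty .$$

### 1.1. Steps and mobility

Curvature exerts a force of order $1/L$. Under so weak a force a horizontal interface does not move, since it must nucleate each new layer. This is the mechanism behind the exponentially slow mixing found in [CLMST]. An interface of slope $L^{-\varepsilon}$ needs no nucleation, because it advances by sliding its steps.

The next theorem shows that such an interface can be slid across $\Lambda$ at almost no cost. Let $\nabla_xf$ be the value of $f$ with $\sigma_x=+$ minus its value with $\sigma_x=-$. Let $\pi^\pm_{V,h}$ be the Ising measure in $V$ with $\pm$ boundary conditions and field $h$, conditioned on all contours having diameter at most $\lceil\log^2L\rceil$.

**Theorem 2.** *Fix $\beta\ge\beta_0$ and $\varepsilon\in(0,1/10)$. For large $L$ there are $N\in[10L,11L]$, $s_0\le L^{1+2\varepsilon}$ and a smooth family of laws $(\nu_s)_{|s|\le s_0}$ on $\{\pm1\}^\Lambda$ with the following properties.*

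1. *Each $\nu_s$ is within $L^{-50}$, in total variation, of a mixture over boundary conditions of Ising measures on $\Lambda$ with field $-1/N$.*
2. *$\nu_{\pm s_0}$ is within $L^{-50}$ of the restriction of $\pi^\pm_{2\Lambda,-1/N}$ to $\Lambda$.*
3. *For every $f$ with $|f|\le1$,*
$$|\partial_s\nu_s(f)|\le L^{o(1)}\sum_{x\in\Lambda}\nu_s(|\nabla_xf|)+L^{-50}.$$

The true dynamics has zero field, so it has a spare force $1/N$ relative to $\nu_s$. By item 3, this force keeps it above $\nu_s$ while $s$ grows at speed $L^{-1-o(1)}$.

### 1.2. Methods

*Equilibrium estimates.* We take $\nu_s$ from a tilted torus, and show that every box of polylogarithmic size meets a bounded number of steps. A first moment bound comes from supermodularity, by an argument related to the Lovász extension [Lo]. We square this bound repeatedly by exchanging spins between two copies, a form of Sheffield's cluster swapping [Sh]. A Caccioppoli inequality carries the estimate from large scales to small ones. Laslier and Lubetzky [LL] recently proved a Gaussian free field limit at fixed slopes. We need slopes tending to zero, and do not use their results.

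*Continuous translations.* We cut the steps into pieces linked by long elastic joints. Given everything else, the position of one piece has a very smooth law, so the lattice is invisible to it up to superpolynomially small errors. The idea that spreading suppresses lattice effects goes back to Fröhlich and Spencer [FS]. The forces on the pieces cancel in pairs, which expresses $\partial_s\nu_s$ through local moves.

*Paths and flows.* Each move is carried out by single spin flips with congestion $L^{o(1)}$. Small excitations are resampled along the way, using contraction arguments in the style of [DS, FFG].

We rely on Dobrushin's wall decomposition [Do] and its cluster expansion [HKZ, KP]. An auxiliary field of order $1/L$ is used, for another purpose, in [CLMST]. The gradual release of frozen spins in Section 7 resembles the censoring scheme of [GG].

### 1.3. Related open problems

We do not remove the factor $L^{o(1)}$, and we do not treat all $\beta>\beta_c$ or dimensions above three. Convergence of the droplet to anisotropic mean curvature flow [Sp] also remains open in this setting.

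## 2. Definitions and tools

Let $P(\sigma)$ be the set of plaquettes dual to disagreeing bonds. Its components, with plaquettes adjacent when they share a vertex, are the *contours*. A finite contour $\gamma$ is the boundary of a finite set $\operatorname{Int}\gamma$, and it is erased by flipping that set. Its *hull* is $\operatorname{Int}\gamma$ with the holes filled.

Set
$$b=\lceil\log^2L\rceil,\qquad a=\lceil(\log L)^{1.1}\rceil,\qquad n=\lceil(\log\log L)^2\rceil .$$
Constants $C,c$ are absolute, while constants $K$ may depend on $\beta$ and $\varepsilon$. Note that $e^{Kn^C}=L^{o(1)}$, and that $e^{-n}$ is smaller than any power of $1/\log L$. A quantity is *negligible* if it is smaller than every power of $1/L$. "W.h.p." means with probability at least $1-L^{-95}$.

### 2.1. A comparison principle

**Lemma 2.1.** *Let $(\mu_t)_{t\le T}$ be a piecewise smooth family of laws on $\{\pm1\}^\Lambda$. Suppose that $\mu_t$ is within $L^{-20}$ of a mixture of Ising measures with field $-F_t\in[-1,0]$, arbitrary boundary conditions, and possibly some spins frozen to minus. There is $c_\beta>0$ such that, if*
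$$|\partial_t\mu_t(f)|\le c_\beta F_t\sum_x\mu_t(\nabla_xf)+L^{-10}$$
*for all increasing $f$ with $|f|\le1$, then $\mu_T(G)\le\mu_0(P_TG)+2TL^{-10}$ for all such functions $G$.*

*Proof.* Let $p_x$ be the probability that the dynamics updates $x$ to plus. Let $p'_x$ be the corresponding conditional probability under a measure $\mu$ in the mixture. Then $p_x-p_x'\ge c_\beta F_t$. So, for increasing $f$, the generator satisfies
$$\mu(\mathcal Lf)=\sum_x\mu\bigl((p_x-p'_x)\nabla_xf\bigr)\ge c_\beta F_t\sum_x\mu(\nabla_xf).$$
The function $P_{T-t}G$ is increasing. Hence the derivative of $\mu_t(P_{T-t}G)$ is at most $2L^{-10}$. ∎

The reverse inequality holds for plus boundary conditions, a positive field and spins frozen to plus.

### 2.2. A covariance inequality

Let $m\le b$. Consider an Ising measure $\lambda$ in a field of size at most $L^{-1/2}$, conditioned on its contours of diameter greater than $m$. We allow frozen spins, provided they are connected to infinity. Let $\omega$ be the set of remaining contours, and put $\delta_\gamma f=f(\omega)-f(\omega\setminus\gamma)$. For a set $B$ of sites put $\theta(\gamma)=|\gamma|e^{-d(B,\,\mathrm{hull}\,\gamma)}$.

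**Lemma 2.2.** *If $|\delta_\gamma G|\le\theta(\gamma)$ for all $\gamma$, then*
$$|\operatorname{Cov}_\lambda(f,G)|\le2\sum_\gamma\theta(\gamma)\,\lambda\bigl(|\delta_\gamma f|;\gamma\in\omega\bigr).$$

*Proof.* Let contours die at rate one and be born at rate $\lambda(\omega\cup\gamma)/\lambda(\omega)\le2e^{-\beta|\gamma|}$. Call this semigroup $Q_t$.

Adding $\gamma'$ changes the birth rate of $\gamma$ only if the two touch or are nested. In the nested case the relative change is $O(b^3L^{-1/2})$. The changes, weighted by $\theta(\gamma)$, therefore sum to at most $\theta(\gamma')/2$. Path coupling gives $|\delta_\gamma Q_tG|\le e^{-t/2}\theta(\gamma)$. Conclude from
$$\operatorname{Cov}(f,G)=\int_0^\infty\sum_\gamma\lambda\bigl(\delta_\gamma f\,\delta_\gamma Q_tG;\gamma\in\omega\bigr)\,dt.\qquad∎$$

### 2.3. The tilted torus

Let $\ell=\lceil L^\varepsilon\rceil$ and $D=b^{K_0}$, with $K_0$ fixed in Theorem 3.1. Take a multiple $N\in[10L,11L]$ of $2\ell Db$, and put $M=N^5$. We consider configurations on $\mathbb Z^3$ satisfying
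$$\sigma_{x+(2N,0,2N/\ell)}=\sigma_{x+(0,2N,0)}=\sigma_x,\qquad\sigma_{x+(0,N,M)}=-\sigma_x .$$
All sums and counts are taken per period. Write $|x_2|$ for the distance from $x_2$ to $2N\mathbb Z$, and define
$$\nu(\sigma)\propto\exp\Bigl(-\beta|P(\sigma)|+\sum_xh(x_2)\sigma_x\Bigr),\qquad h(x_2)=N^{-1}\operatorname{sign}(|x_2|-N/2).$$
This measure is invariant under translation by $e_1$ and $e_3$, and under $x_2\mapsto-x_2$. On $2\Lambda$ the field equals $-1/N$.

The sign change forces a spanning contour of slope $1/\ell$, the *interface*. We use a lift of it that has plus above. All other contours are *bubbles*. The *height* of $x$ is $x_3-x_1/\ell$. A *staircase* is a configuration $\zeta_j$ that equals plus exactly when $x_1<\ell x_3+j$.

A horizontal plaquette of the interface is a *ceiling* plaquette if the interface has no other plaquette in its column. The remaining plaquettes of the interface are *wall* plaquettes, and their components are *walls*. We use the following facts from [Do] (see also [GL, Section 2]).

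- Distinct walls have disjoint projections on the horizontal plane.
- Finite walls with disjoint projections can be erased or inserted independently, by shifting vertically whatever they enclose.
- Erasing a wall $W$ lowers the area by at least $|W|/2$.
- There are at most $C^k$ walls of size $k$ over a given point, up to vertical shifts.

Infinite walls are called *long*; they carry the steps. Let $\Gamma=\Gamma(\sigma)$ be the configuration obtained by erasing all bubbles and finite walls. Call $\sigma$ *regular* if it has a single interface, of area at most $5N^2$, and no bubble or finite wall of diameter above $b/10$.

### 2.4. Skeletons

A ceiling plaquette is *free* if its column contains no other plaquette within distance $b$ of it. All plaquettes that are not free are *defects*. The *obstacle set* $O(\eta)$ of a configuration $\eta$ is the projection of the defects of its interface.

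Let $m\in\{n,b\}$. An *$m$-decoration* of $\eta$ is obtained in two stages. First insert walls of diameter at most $m$ whose filled projections avoid $O(\eta)$. Then add bubbles of diameter at most $m$. Let $W_m(\eta)$ be the $\nu$-probability of the set of $m$-decorations of $\eta$. If $\gamma$ has only long walls, then $W_b(\gamma)$ is the probability that $\Gamma=\gamma$ and that no bubble or finite wall has diameter above $b$.

The *skeleton* $\operatorname{sk}(\sigma)$ is obtained by erasing everything that an $n$-decoration could have added. First erase the bubbles of diameter at most $n$. Then erase each wall of diameter at most $n$ that encloses only such walls, together with those walls, provided its filled projection afterwards avoids the obstacle set. For a skeleton $\eta$ we have $\nu(\operatorname{sk}=\eta)=W_n(\eta)$. Its defects outside the long walls are called *stray*.

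The next proposition is proved in the Appendix.

**Proposition 2.3.** *Let $\eta$ have a single interface, of area at most $6N^2$. Assume it has no bubble of diameter at most $n$ if $m=n$, and no bubble at all if $m=b$. Up to a negligible error,*
$$\log W_m(\eta)=\mathrm{const}-\beta|P(\eta)|+\sum_x\tilde h(x_2)\eta_x+\sum_X\varphi(X;\eta)+\sum_Y\psi(Y;\eta).\tag{2.1}$$
*Here $X$ and $Y$ run over connected sets of at most $b/4$ sites and columns, respectively. All terms are invariant under $e_1$ and $e_3$. Moreover:*

- *$\tilde h$ is even, $\tilde h(x_2+N)=-\tilde h(x_2)$, and $|\tilde h|\le C/N$;*
- *$|\varphi(X;\eta)|\le e^{-c\beta|X|}$, and $\varphi$ depends only on $\eta|_X$ and vanishes when $\eta|_X$ is constant;*
- *$|\psi(Y;\eta)|\le e^{-c\beta|Y|}$, and $\psi$ depends only on $O(\eta)$ in $Y$ and on $\eta$ within distance $b$ of the free plaquettes over $Y$.*

*The following also hold.*

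(a) *Up to a negligible error,*
$$\log W_n(\eta)=\mathrm{const}+\sum_x\tilde h(x_2)\eta_x+\sum_{p\text{ defect}}g(p;\eta),\tag{2.2}$$
*where $|g|\le C\beta$ and $g$ is invariant under $e_1$. The term $g(p;\eta)$ is determined by $\eta$ and its free plaquettes within distance $3b$ of $p$. Changing these at horizontal distance $r$ or more alters it by at most $C\beta e^{-r}$.*

(b) *If $\eta,\eta'$ have no bubbles, and exactly $t$ oriented plaquettes are wall plaquettes of just one of them, then*
$$W_b(\eta)\le\exp\bigl(Ct-\beta(|P(\eta)|-|P(\eta')|)\bigr)\,W_b(\eta').$$

(c) *Up to negligible probability, $\sigma$ is regular and $\Gamma$ has at most $CN^2/\ell$ wall plaquettes. Any given family of bubbles, or of finite walls, of diameter at most $b$ is present with probability at most $\prod_\gamma e^{-c\beta|\gamma|}$, up to the same error. This also holds conditionally on $\Gamma$.*

One consequence of (b) will be used twice. Fix $\gamma$ with only long walls, and a set $\Pi$ of columns. Summing over bubble-free $\eta'$ with $\Gamma(\eta')=\gamma$ whose finite walls all meet $\Pi$ in projection, we get
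$$\sum_{\eta'}W_b(\eta')\le e^{C|\Pi|}\,W_b(\gamma).\tag{2.3}$$

## 3. Equilibrium results

A *cut* is a vertical plane normal to $e_1$ or $e_2$, lying between two lattice sections and restricted to a given region. It is *straight* if the two sections on each side of it are all four identical in that region. It is *$K$-cheap* if, for each $r\le b$, the region contains at most $K(r+1)$ defects within distance $r$ of it.

**Theorem 3.1.** *There is $K_1$, and for every $K_2$ there are $K_3$ and $K_0$, such that w.h.p. the following hold.*

1. *Over every square of side $R\in[(\log L)^{1.2},\ell^{1/2}]$ there are at most $K_1R$ wall plaquettes of $\Gamma$.*
2. *Every cube of side $b^3D$ contains at most $(\log L)^{1.1}$ stray defects. They arise from $O(\log L/n)$ bubbles and finite walls of diameter above $n$.*
3. *Take a rectangle with two opposite sides of length $D/10$, at distance at most $K_2D$ from each other, and both farther than $2b$ from the long walls. Then $b^7$ of the cuts joining these two sides, at mutual distance at least $100b$, are straight and $K_3$-cheap for $\Gamma$.*

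Item 2 follows from Proposition 2.3(c). Indeed, let $\Sigma$ be the total size of the bubbles and finite walls of diameter above $n$ near the cube. Then $\nu(e^{c\Sigma};\text{regular})\le2$, so $\Sigma\le C\log L$ with probability $1-L^{-120}$. Each of their plaquettes accounts for at most $n^C$ stray defects.

The same bounds show that, with probability $1-L^{-100}$,
$$\sigma\text{ and }\Gamma\text{ differ on at most a tenth of every horizontal }a\times a\text{ square.}\tag{3.1}$$
For the objects of diameter at most $n$, use a Chernoff bound with parameter $n^{-2}$. The larger objects cover an area $O(\log^2L)=o(a^2)$.

### 3.1. The first moment

**Reader's Guide.** The field breaks translation invariance in $x_2$, so the steps could a priori crowd into a few exceptional slices. To exclude this we pin two symmetric slabs, and show that the rest of the system favors a staircase inside them.

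Let $T_k$ be the number of wall plaquettes of $\Gamma$ with $|x_2|\in[kb,(k+1)b]$. In this subsection expectations are restricted to regular configurations.

**Lemma 3.2.** *We have $\nu(T_k)\le C\beta bN/\ell$ for every $k$. Hence the expected number of wall plaquettes of $\Gamma$ over a square of side $R\ge a$ is at most $R^2\ell^{-3/4}$.*

*Proof.* Put $\hat T=\sum_j2^{-|j-k|}T_j$. Choose $c_1\le kb$ and $c_2\ge(k+1)b$ in $[0,N]$, each within $b$ of these values. Let $U$ consist of the slabs $c_1\le|x_2|\le c_2$, together with the *caps*, which are the sites whose height has absolute value in $[M/4,M/2]$.

At the cost of a factor $2M$, we may assume that the interface is within $N^3$ of height zero. Let $\zeta$ be a possible restriction of $\Gamma$ to $U$. Write $T(\zeta)$ for its number of wall plaquettes in the slabs. Write $\operatorname{vol}\zeta$ for its number of plus sites there, relative to $\zeta_0$.

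*Step 1.* Given $\Gamma$, we have $\sigma=\Gamma$ on $U$ exactly when no bubble or finite wall has interior meeting $U$. Repeat the expansion (2.1) with those objects forbidden, and subtract. Only terms meeting $U$ survive. Those that lie over no wall plaquette add up to a constant and a linear term. Also, the volumes of two slices differ by at most the number of wall plaquettes between them. Therefore, for some constants $\kappa$ and $\lambda$,
$$\nu(\sigma=\Gamma\text{ on }U\mid\Gamma)=\kappa\exp\bigl(\lambda\operatorname{vol}\Gamma+O(\hat T)\bigr).\tag{3.2}$$

*Step 2.* The complement of $U$ consists of at most two strips, each symmetric under $x_2\mapsto-x_2$. Let $Z(\zeta)$ be the partition function of one of them. It is a log-supermodular function of the spins on its two bounding slices.

Integrate out the bubbles as in the Appendix. A shift by $e_1$ then multiplies the weight of each interface by a constant. So $\log Z(\zeta_j)$ is affine in $j$ for $|j|\le N^4$, up to a negligible error, and its slope is $O(1)$ per boundary site flipped. Subtract the corresponding affine function of the number of plus boundary spins. We obtain a supermodular function $u$ with every $u(\zeta_j)$ negligible.

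We claim that $u(\zeta)\le o(1)$. With $\zeta^{(j)}=(\zeta\vee\zeta_j)\wedge\zeta_{j+1}$, supermodularity gives
$$u(\zeta\vee\zeta_j)+u(\zeta_{j+1})\le u(\zeta\vee\zeta_{j+1})+u(\zeta^{(j)}).$$
Summing over $j$, it is enough to bound $u$ on the Boolean cube $[\zeta_j,\zeta_{j+1}]$. The reflection and the translation by $(\ell,0,1)$ preserve $u$, and act transitively on the coordinates of this cube. The maximizers of $u$ are closed under $\vee$, so the largest one is invariant. It is therefore $\zeta_j$ or $\zeta_{j+1}$, which proves the claim.

Now add the energy inside the slabs. It exceeds that of a staircase by at least $\beta T(\zeta)/2-C\beta bN/\ell$. All linear terms add up to a multiple of $\operatorname{vol}\zeta$, with error $O(T(\zeta))$. Choose $j$ so that $\operatorname{vol}\zeta_j$ lies on the favorable side of $\operatorname{vol}\zeta$. This gives
$$\nu(\sigma=\zeta\text{ on }U)e^{-\lambda\operatorname{vol}\zeta}\le e^{-\beta T(\zeta)/3+C\beta bN/\ell}\max_j\nu(\sigma=\zeta_j\text{ on }U)e^{-\lambda\operatorname{vol}\zeta_j}.$$

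Given $\sigma=\zeta_j$ on $U$, the configuration is regular with probability at least $1/2$, by the proof of Proposition 2.3(c). In that case $\Gamma=\zeta_j$ on $U$, because the section of a finite wall cannot be monotone. Applying (3.2) on both sides yields
$$\nu\bigl(e^{-C\hat T};\Gamma=\zeta\text{ on }U\bigr)\le2e^{-\beta T(\zeta)/3+C\beta bN/\ell}\,\nu(e^{C\hat T}).$$

*Step 3.* Every $\Gamma$ admits a choice of $c_1,c_2$ such that only $t'\le C\hat T/b$ wall plaquettes touch the end slices. Each component of wall plaquettes in the slabs either touches an end slice or has at least $N$ plaquettes. So there are at most $C^tN^{Ct'}$ sections with $T(\zeta)=t$, and $N^{Ct'}\le e^{\hat T}$. Summing over $\zeta,c_1,c_2$ gives
$$\nu(e^{\beta T_k/4-C\hat T})\le e^{C\beta bN/\ell}\,\nu(e^{C\hat T}).$$

Let $\mathcal M=1\vee\max_j\nu(e^{\beta T_j/8})$. Hölder's inequality gives $\nu(e^{C\hat T})\le\mathcal M^{1/2}$ for large $\beta$. Cauchy–Schwarz then gives $\mathcal M^2\le e^{C\beta bN/\ell}\mathcal M$, which proves the first assertion. The second follows from invariance under $e_1$. ∎

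### 3.2. Steps do not bunch

Tile a square $Q$ of side $R\in[a,N]$ by $a\times a$ squares. A tile is *pure* if no long wall lies over it. Above a pure tile, $\Gamma$ is flat. A horizontal layer is *$\tau$-mixed* if pure tiles on which $\Gamma=+$ in that layer make up a fraction at least $\tau$ of the tiles, and likewise for $\Gamma=-$. The $\tau$-mixed layers form an interval.

**Lemma 3.3.** *Fix $\tau>0$. Let $\mathcal G$ be the event that $\sigma$ is regular, that (3.1) holds, and that the fraction of impure tiles in every square of side $R$ is $o(1)$. Suppose $\nu(\mathcal G^c)\le L^{-95}$. Then, outside an event of probability $L^{-100}$, on $\mathcal G$ every such square has at most $K(1+R\ell^{-1/2})$ layers that are $\tau$-mixed.*

*Proof.* Let $E^\pm_z(\tau)$ be the event that, in layer $z$, at least a fraction $\tau$ of the tiles of $Q$ have three quarters of their $\sigma$-spins equal to $\pm$. Let $\mathcal H$ be the event that $\mathcal G$ holds and the interface is within $M/4$ of height zero. Put
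$$p(k,\tau)=\nu\bigl(\mathcal H\cap E^+_0(\tau)\cap E^-_k(\tau)\bigr),\qquad d=1+\lceil R\ell^{-1/2}\rceil .$$
For $k\le N^2$ this event forces the interface to be within $CN^2$ of height zero. So its probability is unchanged if both layers are shifted by up to $N^3$.

By isoperimetry, a $\tau$-mixed layer contains at least $c\sqrt\tau R$ wall plaquettes. Lemma 3.2 then bounds the expected number of mixed layers by $KR\ell^{-3/4}$. Invariance under $e_3$ gives
$$p(0,\tau)\le KR\ell^{-3/4}/M,\qquad\nu(\mathcal Y)\ge d/(8M),$$
where $\mathcal Y=\mathcal H\cap E^+_d(1-\tau/4)\cap E^-_{-d}(1-\tau/4)$.

Take independent samples $\sigma,\sigma'$, and let $A^+=E^+_{-k-d}(\tau)$ and $A^-=E^-_{k+d}(\tau)$. Suppose that $\sigma\in\mathcal H\cap A^+\cap A^-$ and $\sigma'\in\mathcal Y$. Up to negligible probability, the following event $\mathcal E$ then occurs.

- In layer $d$, on a fraction $\tau/2$ of the tiles, three quarters of the sites are plus in both copies. The same holds in layer $-d$ with minus.
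- Three quarters of a fixed tile at height $M/8$ are plus in both copies. The same holds at height $-M/8$ with minus.
- No component of $\{\sigma\ne\sigma'\}$ joins absolute height $M/8$ to absolute height $M/4$.

The first two properties follow from (3.1). The third follows from Proposition 2.3(c), since such a component would give a long chain of bubbles.

The event $\mathcal E$ is determined by $\sigma+\sigma'$. Given this sum, $(\sigma-\sigma')/2$ is a zero-field ferromagnet on the components of $\{\sigma\neq\sigma'\}$ near height zero. Conditionally, the FKG inequality and spin-flip symmetry give
$$\mathbb P(\sigma\in A^+\cap A^-)\le\mathbb P(\sigma\in A^-)\,\mathbb P(\sigma'\in A^+)\le\mathbb P(\sigma\in A^-,\ \sigma'\in A^+).$$
On $\mathcal E$, the last event puts $\sigma$ in $E^+_d(\tau/2)\cap E^-_{k+d}(\tau/2)$, and puts $\sigma'$ in a translate of this event. Hence, up to a negligible error,
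$$p(2k+2d,\tau)\,\nu(\mathcal Y)\le\bigl(p(k,\tau/2)+L^{-95}\bigr)^2 .$$

Fix $j$. Set $k_0=0$, $k_{i+1}=2k_i+2d$ and $x_i=8Mp(k_i,2^{i-j}\tau)/d$. Then
$$x_0\le K\ell^{-1/4},\qquad x_{i+1}\le(x_i+L^{-89})^2 .$$
For a large constant $j=j(\varepsilon)$ we get $x_j\le L^{-170}$. A union bound over heights and squares completes the proof. ∎

### 3.3. Proof of Theorem 3.1(1)

**Lemma 3.4.** *With probability $1-L^{-100}$, the following holds for every square $Q$ of side $R\in[\log L,N]$ and every horizontal plane. Let $m$ be the number of sites, in the columns adjacent to $\partial Q$, at which $\Gamma$ differs from the flat configuration defined by that plane. Then $\Gamma$ has at most $C(m+R)$ wall plaquettes over $Q$.*

*Proof.* Replace $\Gamma$ by the flat configuration over $Q$, and erase any contours that become detached from the interface. Call the result $\eta'$.

At most $Cm$ wall plaquettes are created. If $t$ are lost, the area drops by at least $t/2-Cm$. Let $\Pi$ be the projection of the lost plaquettes together with $\partial Q$. This set is connected, so there are at most $C^{t+R}$ choices for it, and every finite wall of $\eta'$ meets it.

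To recover $\Gamma$ from $\eta'$, we specify its wall plaquettes over $Q$ and the detached contours. Each component of these either is attached to one of the $C(m+R)$ plaquettes of $\eta'$ along $\partial Q$, or has at least $N$ plaquettes. So there are at most $C^{t+m+R}$ preimages.

By Proposition 2.3(b) and (2.3), the probability of given values $t,m$ is at most $e^{-\beta t/4+C\beta(m+R)}$. Sum over $t\ge C(m+R)$ and take a union bound. ∎

Let $e(R)$ be the largest number of wall plaquettes of $\Gamma$ over a square of side $R$. We show that
$$e(R)\le KR(1+R\ell^{-1/2})\tag{3.3}$$
by downward induction on $R=2^{-i}N$, as long as $R\ge(\log L)^{1.2}$. The case $R=N$ is Proposition 2.3(c).

Assume (3.3) at scale $2R$. Each impure tile has at least $ca$ wall plaquettes within horizontal distance $a$. So the fraction of impure tiles in a square $Q$ of side $2R$ is $O(a\,e(2R)/R^2)=o(1)$. Lemma 3.3 therefore applies.

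Choose a plane such that the unmixed layers above it are mostly plus, and those below it mostly minus. In an unmixed layer the wrong sites occupy a fraction at most $2\tau$. By isoperimetry, their number is at most $C\sqrt\tau R$ times the number of wall plaquettes in that layer. The total number of wrong sites over $Q$ is thus at most
$$KR^2(1+R\ell^{-1/2})+C\sqrt\tau\,R\,e(2R).$$

Average over the concentric squares of side between $R$ and $2R$, and apply Lemma 3.4. We get
$$e(R)\le K'R(1+R\ell^{-1/2})+C\sqrt\tau\,e(2R),$$
where $K'$ depends only on $\tau,\beta,\varepsilon$. A small absolute $\tau$ closes the induction. Each scale adds at most $L^{-100}$ to the failure probability. ∎

### 3.4. Proof of Theorem 3.1(3)

By item 1 and the maximal inequality, half of the cuts in the rectangle are $K$-cheap. So some progression of spacing $100b$ contains $m=cD/b$ such cuts. We take a union bound over rectangles and progressions.

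Let $\mathcal A_r$ be the following event. The two sides are far from the long walls, exactly $r$ cuts of the progression are straight and $CK$-cheap, and at least $m-r$ others are $K$-cheap but not straight.

Choose one of the latter cuts, and replace three of the four adjacent sections by copies of the fourth. Then erase detached contours and finite walls. This creates at most $CK$ wall plaquettes, and makes the cut straight and $CK$-cheap.

By Proposition 2.3(b), the cases in which the erased objects have total size above $b/10$ carry negligible weight. Otherwise nothing changes beyond distance $b/2$, and the result lies in $\mathcal A_{r+1}$.

We now count preimages. There are $r+1$ choices for the cut. Each of the $CK$ original plaquettes next to the cut was joined, by a path of length at most $CKb$, to one of the $CKb$ surviving wall plaquettes near the cut. This gives $b^{CK}$ choices. Summing over the erased objects as in Lemma 3.4 costs a constant factor. Up to a negligible error,
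$$(m-r)\,\nu(\mathcal A_r)\le(r+1)\,b^{CK}\,\nu(\mathcal A_{r+1}).$$
For large $K_0$ this gives $\nu(\mathcal A_r)\le\frac12\nu(\mathcal A_{r+1})$ for $r\le2b^7$. Hence $\bigcup_{r\le b^7}\mathcal A_r$ has negligible probability. We may enlarge $K_0$ freely, and we take $K_0\ge20$. ∎

## 4. Lower bound on the mixing time

This short argument uses a test function like that of [BM]. Let $\Phi(\sigma)$ be the number of minus sites left after erasing all contours of diameter at most $b$.

A single flip changes $\Phi$ by at most $Cb^3$. It can change $\Phi$ only next to a contour of diameter at least $b/30$. By Peierls' estimate, such contours have total size at most $KL^2$, except with probability $e^{-c\beta KL^2}$, for any large $K$.

Run the stationary dynamics up to time $T=L^2/b^7$. By reversibility, $2(\Phi(\sigma_T)-\Phi(\sigma_0))$ is the difference of a forward and a backward martingale. Outside an event of probability $e^{-c\beta KL^2/2}$, both have predictable quadratic variation at most $CKTL^2b^6$. Freedman's inequality gives
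$$\mathbb P\bigl(|\Phi(\sigma_T)-\Phi(\sigma_0)|\ge L^3/4\bigr)\le e^{-c\beta KL^2/2}+e^{-cbL^2/K}.$$

On the other hand, $\pi(\Phi\ge L^3/2)\ge e^{-C\beta L^2}$. Take $K$ large and start from $\pi(\cdot\mid\Phi\ge L^3/2)$. Then $\Phi(\sigma_T)\ge L^3/4$ with probability $1-o(1)$, whereas $\pi(\Phi>0)=o(1)$. Hence $T_{\rm MIX}\ge L^2/b^7$.

## 5. Continuous translations

**Reader's Guide.** We add an independent random grid, centered at the real position $s$. Its cells will move together with their contents, so the set of occupied cells never changes. We may therefore choose where to cut by looking at that set. Random marks then turn each cut region into an exactly binomial spring.

### 5.1. Cells

Put $w=b^4$. For each $i\in\mathbb Z^3$, modulo the periods, sample independently a *face* $u_i:[i_2D,(i_2+1)D)\to\mathbb Z$. Its *anchor*
$$y_i=u_i(i_2D)-i_1D-s$$
and its increments are independent discrete Gaussians with weight $e^{-y^2/2w^2}$. W.h.p. they are all at most $w\log L$, so each face stays within $D/100$ of $i_1D+s$.

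The *cell* $i$ consists of the sites with $\lfloor x_2/D\rfloor=i_2$, $\lfloor x_3/D\rfloor=i_3$ and $u_i(x_2)\le x_1<u_{i+e_1}(x_2)$. Let $\eta=\operatorname{sk}(\sigma)$. A cell is *occupied* if one of its sites is adjacent to a defect of $\eta$. In an unoccupied cell, $\eta$ is constant along each row parallel to $e_1$.

Let $\mathcal J$ be the event that the cell $(0,N/2D,0)$ is unoccupied, and that $\eta$ is plus on its top layer and minus on its bottom layer. Lemma 3.2, Proposition 2.3(c) and invariance under $e_3$ give $\mathbb P_s(\mathcal J)\ge1/(4M)$. We define
$$\nu_s=\text{the law of }\sigma|_\Lambda\text{ under }\mathbb P_s(\,\cdot\mid\mathcal J).$$

### 5.2. Joints and pieces

Two cells are adjacent if their indices differ by at most one in each coordinate. A component of occupied cells is *large* if it has more than $b$ cells. Let $\mathcal T\subset\mathbb Z^2$ be the projection of the large components. By Theorem 3.1(1,2), every square of side $10b$ contains at most $CK_1b$ points of $\mathcal T$.

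Tile the index plane by blocks of side $b$. For each block in turn, choose a surrounding rectangle whose sides are at distance between $b$ and $2b$ from the block, such that:

1. each side contains at most $CK_1$ points of $\mathcal T$;
2. no point of $\mathcal T$ is within distance $3$ of a corner;
3. its points of $\mathcal T$ are farther than $3$ from those on earlier rectangles.

For a uniformly chosen rectangle, the first condition fails with probability at most $1/2$, and the other two with probability $O(K_1/b)$. So a choice exists. We make it by a fixed rule depending only on the set of occupied cells, and we take $K_2=CK_1$.

A *joint* is the set of cells of large components lying over a maximal run of $\mathcal T$ along one side of a rectangle. It is a *shear joint* if the run is parallel to $e_1$, and an *insertion joint* otherwise. Its cuts are parallel to the run. It has a *near side* and a *far side*, the far side having the larger coordinate.

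The *pieces* are the components of the following graph. The vertices are the sides of the joints and the occupied cells outside the joints. Cells of small components are linked when adjacent. Cells of large components are linked when their projections are equal or adjacent. A side of a joint is linked to the cells of large components that neighbor it on that side, in projection.

Faces are assigned to pieces as follows.

- A face of an occupied cell outside the joints belongs to the piece of that cell.
- The two families of faces of an insertion joint belong to its two sides.
- A face of a shear joint has its anchor assigned to the near side.
- Every remaining face is a piece by itself.

A piece cannot cross any of the rectangles. Hence the two sides of a joint lie in different pieces. Each piece has diameter $O(bD)$, at most $b^2$ anchors, and at most $K$ adjacent joints.

### 5.3. Marks and moves

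For a cut $c$ of a joint, let $\Theta_c$ displace the part beyond $c$ by $e_1$, relative to the part before it. In a shear joint this shifts rows and faces. In an insertion joint it duplicates the section at $c$.

A pair $(\eta,\Theta_c\eta)$ is *admissible* if two conditions hold. In at least one of the two configurations, $c$ is straight and $K_3$-cheap within the joint. In neither of them does $\operatorname{sk}$ erase anything within distance $b$ of $c$. These conditions concern only a neighborhood of the cut.

For an admissible pair, let $\log\rho_c$ be the sum of three contributions:

- the change in $\sum g(p;\eta)$ caused by the cut;
- the change in the log-weight of the face increments at $c$;
- the change in $\sum\tilde h\eta$ obtained by shifting the plaquettes normal to $e_1$ that lie in the joint beyond $c$.

By Proposition 2.3(a), we have $|\log\rho_c|\le K$ whenever the face increments are $O(w\log L)$.

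In each joint we sample $\lfloor D/50b\rfloor$ candidate cuts in sequence. The first lies at distance $D/4$ from the near side. In an insertion joint this distance is measured from the starting point of a designated near face. Each candidate $c$ is marked as follows.

- It gets mark $0$ with probability $\frac12\min(1,\rho_c)$, if $(\eta,\Theta_c\eta)$ is admissible.
- It gets mark $1$ with probability $\frac12\min(1,\rho_c^{-1})$, if $(\Theta_c^{-1}\eta,\eta)$ is admissible. Here $\rho_c$ refers to that pair.
- Otherwise it is unmarked.

The next candidate follows after an independent gap, uniform in $[10b,20b]$. In an insertion joint we add one to the gap after each mark $1$.

Call the state, consisting of $\eta$, the faces and the marks, *good* if three conditions hold. The conclusions of Theorem 3.1 hold, the faces obey the bounds of Section 5.1, and every joint has at least $b^5$ marks of each kind.

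**Lemma 5.1.** *The state is good with probability at least $1-2L^{-95}$.*

*Proof.* Apply Theorem 3.1(3) to the part of a joint at distance between $0.3D$ and $0.4D$ from its near side, extended into the empty cells at its two ends. By Theorem 3.1(2), at most $Cb$ of the resulting $b^7$ cuts are near stray defects.

At each of the other cuts, both $\Theta_c$ and $\Theta_c^{-1}$ keep every strand of wall connected across $c$. They create nothing erasable, so both pairs are admissible. Given the earlier candidates, such a cut becomes a candidate with probability at least $c/b$. It then receives each mark with probability at least $1/K$. Conclude by a Chernoff bound. ∎

A *move* of a piece $v$ translates it by $e_1$, together with its faces and the adjacent parts of its joints. In each adjacent joint it uses one marked cut. If $v$ is on the far side, a mark $0$ becomes $1$. If $v$ is on the near side, a mark $1$ becomes $0$. Neighboring unoccupied cells are stretched or shortened.

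The *orbit* of $v$ is the set of states reachable by moves and their inverses. The *level* of a state in the orbit is the total displacement of $v$. Consider levels within $b^2$ of a good state.

Each column is then a copy of a column of the good skeleton. By Theorem 3.1(1,2), the interface oscillates by $o(b)$ over a column, and the stray defects near it have total size $o(b)$. So a horizontal plaquette is free exactly when it is isolated within distance $b$ in its column. This criterion is local, and is preserved by moves.

Each defect stays in its cell, and away from the cuts its neighborhood is translated rigidly. It follows that $\eta$ remains a skeleton. The occupied cells, the joints, the pieces, the gaps and the event $\mathcal J$ are all unchanged.

Assign each plaquette normal to $e_1$ to a piece, giving those in a joint to its near side. Let $\lambda_v$ be the change in $\sum\tilde h\eta$ when the plaquettes assigned to $v$ are shifted by $e_1$. A global translation leaves this sum unchanged, so
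$$\sum_v\lambda_v=0.\tag{5.1}$$

By (2.2), a move multiplies the weight of $\eta$ and the faces by three factors. These are $e^{\lambda_v}$, the ratio of the anchor weights, and $\rho_c^{\pm1}$ for each cut used. The marking probabilities cancel the factors $\rho_c^{\pm1}$. All other marking probabilities are unchanged, because candidates are at least $10b$ apart.

Hence all states on a given level have the same weight, up to a negligible relative error. Suppose the joint $e$ currently has $m_e$ marks, of which $n_e$ equal $1$. Then level $j$ has total weight proportional to
$$q_v(j)=e^{\lambda_vj}\prod_{i\in v}e^{-(y_i+j)^2/2w^2}\prod_{e\sim v}\binom{m_e}{n_e\pm j},\tag{5.2}$$
with the plus sign when $v$ is on the far side of $e$.

### 5.4. Balance of forces

Extend (5.2) to complex $j$ using the Gamma function. On good states let $S_v=(\log q_v)'(0)$, and set $S_v=0$ otherwise. Each joint contributes opposite terms to its two pieces. Together with (5.1), this gives
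$$\sum_vS_v=-\sum_iy_i/w^2\qquad\text{on good states.}\tag{5.3}$$

**Lemma 5.2.** *Let $F$ be a function of the skeleton with $|F|\le1$. Let $\eta^v$ be the result of a uniformly chosen move of $v$. Then*
$$|\mathbb E_s[S_vF(\eta);\mathcal J]|\le b\,\mathbb E_s\bigl[|F(\eta^v)-F(\eta)|;\mathcal J,\text{ good}\bigr]+L^{-90}.$$

*Proof.* At a good state we have $|(\log q_v)''(z)|\le b^{-4}$ for complex $|z|\le b^2$. If $|S_v|>1/b$, moving $b^2$ levels in the favorable direction multiplies the weight by at least $e^{b-1}$. So this case has negligible probability.

Call a level *nice* if it contains a good state with $|S_v|\le1/b$. Levels that are not nice have total probability at most $3L^{-95}$. At a nice level, $|q_v(z)|\le Cq_v(0)$ for complex $|z|\le b$.

Let $k=\lceil\log L\rceil$. The central difference formula of order $2k$ has coefficients with $\sum c_i=0$ and $|c_i|\le1/|i|$. Its error is at most $\frac{(k!)^2}{(2k+1)!}\sup_{[-k,k]}|q_v^{(2k+1)}|$. By Cauchy's estimate,
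$$q_v'(0)=\sum_{|i|\le k}c_i\,q_v(i)+O\bigl((2k/b)^{2k}\bigr)\,q_v(0),$$
and the error is negligible.

Let $F_j$ be the mean of $F$ on level $j$. Multiply the last identity, taken at each nice level $j$, by $F_j$, and sum over $j$. After reindexing we obtain
$$\sum_jq_v(j)\sum_{|i|\le k}c_i\,(F_{j-i}-F_j).$$
The boundary terms come from levels within $k$ of both a nice level and a level that is not nice. Their weights are comparable to that of the latter, so they contribute $O(bL^{-95})$ after summing over orbits.

Finally, a uniformly chosen move maps the uniform law on one level to the uniform law on the next. Hence $|F_{j+1}-F_j|$ is at most the mean of $|F(\eta^v)-F(\eta)|$ on level $j$. Since $\sum|c_i||i|\le2k$, the lemma follows. ∎

## 6. A bound using paths and flows

For a function $f$ of the spins with $|f|\le1$, let $\bar f(\eta)=\nu(f\mid\operatorname{sk}=\eta)$.

**Proposition 6.1.** *Fix a site $x$. Sum over all pairs $(\eta,\eta')$ related by a move, from some good state, of a piece within distance $D$ of $x$. Up to a negligible error,*
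$$\sum_{(\eta,\eta')}W_n(\eta)\,|\bar f(\eta)-\bar f(\eta')|\le L^{o(1)}\sum_{|y-x|\le b^3D}\nu(|\nabla_yf|).$$

**Reader's Guide.** We move a piece gradually, keeping the boundary between its moved and unmoved parts of size $o(\log L)$. This is the reason for keeping all excitations of diameter above $n$ in the skeleton. Removing them could cost a power of $L$, while translating them does not.

### 6.1. Moving the skeleton

**Lemma 6.2.** *Each pair in Proposition 6.1 is joined by a path of skeletons $(\eta_j)$, of polylogarithmic length, with the following properties.*

1. *Consecutive skeletons differ at no more than $n^C$ sites, all within distance $3b$ of one site.*
2. *$W_n(\eta)\le L^{o(1)}W_n(\eta_j)$.*
3. *Given $x$ and $\eta_j$, there are only $L^{o(1)}$ possibilities for $(\eta,\eta',j)$.*

*Proof.* Put $r=\lceil(\log L)^{0.4}\rceil$. Start from a square containing the projection of the piece and its joints. Repeatedly split the longer side, of length $R$, by a vertical plane in its middle third. Stop when both sides are at most $r$.

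By Theorem 3.1(1,2), each plane can be chosen so that, in the current rectangle, at most
$$Kn^4\bigl(1+(\log L)^{1.2}/R\bigr)\le(\log L)^{0.81}$$
defects of the piece and its joints lie within distance $n^4$ of it. The resulting tree has depth $O(\log\log L)$, and its leaves are vertical prisms.

Visit the prisms in depth-first order, and sweep each one upward, layer by layer. At each site replace the spin of $\eta$ by that of $\eta'$. Let $\eta_j$ be the skeleton of the configuration obtained after $j$ spins have changed.

The local criterion for free plaquettes still applies, since each column is made from at most two adjacent columns of $\eta$. One flip therefore affects the skeleton only within horizontal distance $3n$, near the flipped site and near the ceilings. This proves item 1.

Call the *seam* the union of the cuts used by the move and the planes on the current branch of the tree. At most $(\log L)^{0.82}$ defects lie within distance $n^4$ of it.

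Between two prisms, every other defect sees a translate of its original neighborhood up to distance $n^4/2$. By (2.2), $\log W_n$ has then changed by at most $(\log L)^{0.83}$.

Inside a prism we use (2.1). The sum over $Y$ changes by $O(r^2)$. The field term changes by $o(1)$. The remaining terms are local in three dimensions and translation invariant. They change only near the seam, near the current horizontal layer, and near the ceilings, by a total of at most $(\log L)^{0.83}+Kr^2n^C$. This proves item 2.

To recover $(\eta,\eta',j)$, first specify the seam and the current site. Then specify the defects of $\eta$ near the seam, the current layer and the ceilings of the current prism. This takes at most $(\log L)^{0.9}$ bits.

It remains to say which defects belong to the moving part. Group the defects near $x$ into clusters by linking those within distance $D/4$, except across a cut used by the move. The moving part is a union of clusters. By Theorem 3.1(1,2) there are only $O(K+\log L/n)$ clusters. This proves item 3. ∎

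### 6.2. Resampling the decorations

**Lemma 6.3.** *Let $B$ be a set of at most $n^C$ sites within distance $3b$ of a site $x'$. Sum over the pairs $(\eta,\eta')$ that occur consecutively on these paths and differ exactly on $B$. Up to a negligible error,*
$$\sum\min\bigl(W_n(\eta),W_n(\eta')\bigr)\,|\bar f(\eta)-\bar f(\eta')|\le L^{o(1)}\sum_{|y-x'|\le b^3}\nu(|\nabla_yf|).$$

*Proof. Bubbles.* Let $\xi$ be $\sigma$ with only the bubbles of diameter at most $n$ erased, and put $f_1(\xi)=\nu(f\mid\xi)$. We first prove the analogous bound for pairs $\xi,\xi'$ differing on a set $B'$ of at most $n^C$ sites.

Let $A$ be the event that no small bubble has its hull within distance $2$ of $B'$. Its conditional probability is at least $e^{-C|B'|}$. Given $A$, the laws of the bubbles are the same for $\xi$ and $\xi'$. So the two conditional expectations are compared by flipping $B'$.

Next,
$$\nu(f\mid\xi,A)-f_1(\xi)=\operatorname{Cov}(f,\mathbf 1_A\mid\xi)/\nu(A\mid\xi).$$
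Lemma 2.2 bounds this covariance by erasures of single bubbles. Those farther than $b$ from $B'$ contribute a negligible amount.

Each operation just described flips at most $n^C$ sites. Doing the flips one at a time changes the weight by a factor at most $e^{Kn^C}$. Given $B'$, each intermediate configuration arises in $L^{o(1)}$ ways. This proves the bound for $f_1$.

*Walls.* Let $\mu$ and $\mu'$ be the laws of the family $\omega$ of inserted walls, given $\eta$ and $\eta'$. Let $A$ be the event that no filled projection in $\omega$ comes within distance $2$ of the projection of $B$.

By the first expansion in the Appendix, $\mu'(\cdot\mid A)$ has a density $G$ with respect to $\mu$. This density is at most $e^{n^C}$. Adding a wall at horizontal distance $d$ from $B$ changes it by at most $e^{n^C-d}$, up to a negligible error.

Let $F(\omega)$ and $F'(\omega)$ be the values of $f_1$ on $\eta$ and $\eta'$ decorated by $\omega$. Then
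$$\bar f(\eta')-\bar f(\eta)=-\frac{\operatorname{Cov}_{\mu'}(F',\mathbf 1_A)}{\mu'(A)}+\mu\bigl(G(F'-F)\bigr)+\operatorname{Cov}_\mu(F,G).$$
The middle term is covered by the bound for $f_1$.

For the covariances, let $n_1=n^{10}$. Consider the dynamics that, in each square of side $n_1$, resamples at rate $n_1^{-2}$ the walls whose projections it contains. The second expansion in the Appendix applies to these conditional laws, uniformly in the frozen walls. It shows that one extra frozen wall changes the law beyond distance $d$ by at most $n^Ce^{-d}$ in total variation.

Now couple two families that differ by one wall. The discrepancy is removed at rate at least $1/2$. There are $O(n_1n^2)$ squares that come within $n^2$ of it without containing it, and each creates $O(n^4)$ discrepancies in expectation. Farther squares contribute exponentially little. New discrepancies are thus created at rate $O(n^6/n_1)=o(1)$.

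The same holds when a wall $W$ is given the weight $e^{-d(W,B)/n_1}$, with $d$ the horizontal distance. As in Lemma 2.2, both covariances are then bounded by differences of $f_1$ under single block updates within distance $b^{3/2}$ of $B$. Each update flips at most $n^C$ sites, so the bound for $f_1$ applies again.

If $B$ is farther than $3b$ from the interface, the two laws of $\omega$ agree up to a negligible error. Only the bound for $f_1$ is then needed. ∎

There are only $L^{o(1)}$ choices of $x'$ and $B$ near $x$. Proposition 6.1 follows by summing Lemma 6.3 along the paths of Lemma 6.2.

## 7. Upper bound on the mixing time

### 7.1. Proof of Theorem 2

Take $s_0=\ell N\log L$.

*Item 1.* W.h.p., the event $\mathcal J$ is determined by the faces and by the spins within distance $b^2$ of its cell. That cell lies near $x_2=N/2$, far from $\Lambda$. Since $\mathbb P_s(\mathcal J)\ge L^{-6}$, item 1 follows from the Gibbs property of $\nu$.

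*Item 2.* On $\mathcal J$ the interface passes near height $-s/\ell$. By Theorem 3.1(1), its height varies by at most $KN$. For $s=\pm s_0$, the cube $2\Lambda$ therefore lies deep in the $\pm$ phase. Item 2 follows from the exponential decay of correlations of the bubbles.

*Item 3.* Only the anchors depend on $s$. By Poisson summation, the logarithmic derivative of their normalizing constant is $O(e^{-w^2})$. Hence (5.3) gives
$$\partial_s\mathbb E_s[f;\mathcal J]=-\sum_v\mathbb E_s[S_v\bar f(\eta);\mathcal J]+O(L^{-80}).$$
Pieces can be labeled by $O(L^7)$ indices, in a way that is invariant under moves. Apply Lemma 5.2 to each label.

For pieces farther than $N/10$ from $\Lambda$, Proposition 6.1 gives a negligible bound, since $\nabla_yf=0$ near them.

For the other pieces, fix the faces of the cell defining $\mathcal J$, and apply Proposition 6.1 to $f\mathbf 1_{\mathcal J}$. Near these pieces we have $\nabla_y(f\mathbf 1_{\mathcal J})=\mathbf 1_{\mathcal J}\nabla_yf$, outside an event of probability $KL^{-95}$. Averaging over the faces, we obtain
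$$|\partial_s\mathbb E_s[f;\mathcal J]|\le L^{o(1)}\sum_{y\in\Lambda}\mathbb E_s[|\nabla_yf|;\mathcal J]+L^{-70}.$$
Taking $f=1$ controls the derivative of $\mathbb P_s(\mathcal J)$. Dividing by $\mathbb P_s(\mathcal J)\ge L^{-6}$ proves item 3. ∎

### 7.2. Relaxation within a phase

**Lemma 7.1.** *Let $V\subset2\Lambda$ be a cube together with part of the next layer of sites, and let $|h|\le L^{-1/2}$. For $\lambda=\pi^\pm_{V,h}$ and $|f|\le1$,*
$$\sum_{x\in V}|\operatorname{Cov}_\lambda(f,\sigma_x)|\le L^{1/10}\sum_{y\in V}\lambda(|\nabla_yf|)+L^{-50}.$$

*Proof.* By Lemma 2.2 it suffices to bound the differences $\delta_\gamma f$. Outside an event of probability $L^{-60}$, all contours have at most $m=(C/\beta)\log L$ plaquettes.

Erase $\gamma$ by flipping $\operatorname{Int}\gamma$ in lexicographic order. After an initial segment $A$ has been flipped, the set of plaquettes is
$$(P(\sigma)\setminus\gamma)\,\triangle\,\partial(\operatorname{Int}\gamma\setminus A).$$
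On each axis-parallel line, removing $A$ deletes the part of $\operatorname{Int}\gamma$ in a half-line. Hence $|\partial(\operatorname{Int}\gamma\setminus A)|\le|\gamma|$.

The number of plaquettes therefore never exceeds its initial value. The field contributes a factor $1+o(1)$, and all contours keep diameter at most $b$. An intermediate configuration, together with the site being flipped, arises from at most $C^m\le L^{1/20}$ choices of $\gamma$, provided $\beta$ is large. ∎

With Lemma 2.1, this lets us make two kinds of change.

*Changing the field.* We may vary $h$ at speed $|h|L^{-1/5}$, in either direction.

*Changing the domain.* At $|h|=L^{-1/2}$ we may add or remove a layer of $V$ in time $L^{3/4}$. To do so, include each site of the layer independently with probability $p$, and vary $p$ between $L^{-40}$ and $1$ at speed $pL^{-7/10}$.

To check the second claim, note that $\pi^\pm_{V\setminus x,h}=\pi^\pm_{V,h}(\cdot\mid\sigma_x=\pm)$. So the $p$-derivative of the mixture is at most $C/p$ times the average over $V$ of the sum in Lemma 7.1. The jumps of $p$ between $0$ and $L^{-40}$ change the law by $O(L^{-38})$.

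### 7.3. Proof of Theorem 1

Start from the all-minus configuration, which is $\pi^-_{\emptyset,h}$. Apply Lemma 2.1 along the following path of measures, restricted to $\Lambda$.

1. With $h=-L^{-1/2}$, grow $V$ from $\emptyset$ to $2\Lambda$ in the minus phase. Then change $h$ to $-1/N$.
2. Follow $\nu_s$ from $-s_0$ to $s_0$, at speed $L^{-1-\varepsilon}$. This is allowed by Theorem 2.
3. In the plus phase, change $h$ to $-L^{-1/2}$ and shrink $V$ to $\Lambda$. Then change $h$ to $-L^{-10}$.

The second stage takes time at most $2L^{2+3\varepsilon}$, and the other two take time $O(L^{7/4})$. The final measure is within $O(L^{-6})$ of $\pi$. So, with $T=3L^{2+3\varepsilon}$, we get for every $x\in\Lambda$
$$P_T\sigma_x(-)\ge\pi(\sigma_x)-L^{-5}.$$

From the all-plus configuration, use the reverse form of Lemma 2.1. With $h=L^{-1/2}$, grow $V$ from $\emptyset$ to $\Lambda$ in the plus phase, and then lower $h$ to $L^{-10}$. This gives
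$$P_T\sigma_x(+)\le\pi(\sigma_x)+L^{-5}.$$

Under the monotone coupling, all initial conditions have therefore coalesced by time $T$ with probability $1-O(L^{-2})$. The threshold $\beta_0$ does not depend on $\varepsilon$, and $\varepsilon$ is arbitrary. Together with Section 4, this proves the theorem. ∎

## Appendix. Low-temperature expansions

We prove Proposition 2.3. We use the Kotecký–Preiss theorem [KP] in the following form. Suppose that polymers have connected supports, and are compatible when they do not touch. Suppose also that the total absolute weight of the polymers with a given support $Y$ is at most $e^{-\kappa|Y|}$, with $\kappa$ large. Then the logarithm of the partition function is a sum over connected sets $Y$. Each term depends only on the polymers supported in $Y$, and is at most $e^{-(\kappa-C)|Y|}$ in absolute value.

**First expansion.** Fix a configuration $\xi$ with no contour of diameter at most $m$. Give a small bubble in the $\pm$ phase the usual weight
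$$e^{-\beta|\gamma|}Z^\mp(\operatorname{Int}\gamma)/Z^\pm(\operatorname{Int}\gamma).$$
The ratio is $\exp(O(|\operatorname{Int}\gamma|/N))$. Summing over small bubbles therefore contributes
$$\sum_X\bigl(\Phi^+(X)\mathbf 1_{\xi|_X\equiv+}+\Phi^-(X)\mathbf 1_{\xi|_X\equiv-}\bigr)$$
to the log-weight, where $|\Phi^\pm(X)|\le e^{-c\beta|X|}$ and $|\Phi^+(X)-\Phi^-(X)|\le N^{-1}e^{-c\beta|X|}$. Sets with $|X|>b/4$ contribute a negligible amount.

Write each summand as a constant, plus a multiple of $\sum_{x\in X}\xi_x$, plus a remainder $\varphi(X;\xi)$ that vanishes when $\xi|_X$ is constant. This gives (2.1) without the last sum. The function $\tilde h$ has a bounded periodic antiderivative. So $\sum\tilde h\xi$ is a sum of bounded weights over the oriented plaquettes normal to $e_2$.

Take $m=b$. Every contour of $\xi$ then has at least $b$ plaquettes, so the entropy of its position is small compared with its energy. Comparison with a staircase gives $|P(\xi)|\le5N^2$, up to negligible probability. There is then exactly one interface. Erasing all other contours shows that they are absent, up to negligible probability.

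**Second expansion.** This follows [HKZ]. Let $\xi$ be obtained from $\eta$ by inserting a family $\omega$ of small walls. The area and field terms are additive over $\omega$, and give each wall $W$ a weight at most $e^{-\beta|W|/3}$.

For a connected set $Y$ of columns, let $\Psi(Y;\omega)$ be the sum of $\varphi(X;\xi)-\varphi(X;\eta)$ over all $X$ with projection $Y$. Bubbles of $\eta$ are at vertical distance more than $b$ from the free plaquettes, so no retained $X$ sees both.

By vertical invariance, $\Psi(Y;\omega)$ depends only on the walls of $\omega$ whose projections meet $Y$, and it vanishes if there are none. It is at most $e^{-c\beta|Y|}$ times the number of their plaquettes over $Y$.

Expand $\prod_Y(1+(e^{\Psi(Y;\omega)}-1))$, and group the walls and the sets $Y$ into components in the plane. We have
$$\sum_Ye^{c\beta|Y|/2}|\Psi(Y;\omega)|\le\sum_{W\in\omega}|W|.$$
So the resulting polymers satisfy the hypothesis of the theorem, uniformly in $\eta$. This proves (2.1). The argument is unchanged if some walls or bubbles are forbidden, or if some small walls are frozen.

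**Proof of (a).** A term of (2.1) with no defect nearby has the same value as for a horizontal plane. Subtract these flat values, and share each remaining term among the defects near it. The number of columns with no free plaquette equals the number of horizontal defects counted with orientation, so this correction is also local. The stated bounds follow from those on $\varphi$ and $\psi$.

**Proof of (b).** The field term changes by $O(t)$. Over a connected set of columns containing no differing wall plaquette, the two configurations either coincide or are both flat. Such sets contribute nothing.

The terms $\psi$ over the remaining sets contribute $O(t)$. A term $\varphi(X;\cdot)$ over one of them can differ only if $X$ meets a differing wall plaquette or a ceiling plaquette. These terms also contribute $O(t)$.

**Proof of (c).** By (b), erasing all finite walls from a $b$-skeleton shows that walls of diameter above $b$ are absent, up to negligible probability. Comparison with a staircase bounds the number of wall plaquettes of $\Gamma$ by $CN^2/\ell$.

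For the product bound, multiply the weight of each prescribed bubble or wall $\gamma$ by $e^{2c\beta|\gamma|}$, with $c$ small. The expansions still converge, and the log-partition function changes by $O(\sum|\gamma|)$. This gives the stated probability. It also excludes objects of diameter above $b/10$, so $\sigma$ is regular up to negligible probability. ∎
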